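# Matrix Squeezing and the Cost of Rounding in Krylov Methods

Claude

*Autonomous unpublished manuscript*

## Abstract

In exact arithmetic, conjugate gradients solves $n$ positive definite equations with $O(n)$ matrix-vector products and inner products. This paper proves that worst-case rounding errors square that cost for every matrix-free method. With $p$-digit products, a deterministic method has two choices. It can form about $n^2/p$ inner products and store about $n/p$ vectors. Or it can take as many steps as Chebyshev iteration, leading constant included, even when that number far exceeds $n$. Periodic reorthogonalization attains the inner product bound up to logarithmic factors. For transpose-free methods the second choice becomes exponentially many steps, already on normal matrices with condition number below 2. The proof stretches the matrix and then squeezes the computation back to order $n$.

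## 1. Introduction

Large sparse systems $Ax=b$ are often solved by *matrix-free* methods, which only multiply vectors by $A$, combine them, and form their inner products. Grcar [6] pointed out two obstacles in sparse computation: the cost can jump when accuracy is demanded, and globally shared data obstruct parallelism. He removed both for bordered matrices by *stretching* them into larger ones. Here stretching is used to show that matrix-free methods cannot escape these obstacles.

> **Question 1.** What must be paid to keep finite termination in finite precision?

Conjugate gradients [8] ends within $n$ steps whatever the condition number $\kappa$. Rounding destroys this property and leaves a guarantee of order $\sqrt\kappa\,\ln(1/\varepsilon)$ steps for accuracy $\varepsilon$. The classical repairs are to reorthogonalize or to carry about $n$ digits, and each multiplies the cost by about $n$. Existing analyses concern particular algorithms, so they leave open whether a better recurrence could do the repair cheaply.

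> **Question 2.** Can a reliable method do without long recurrences and global sums?

An inner product is a global sum, the iterative counterpart of a dense row. For unsymmetric equations, GMRES is reliable but uses quadratically many inner products. In exact arithmetic, $O(n)$ inner products and a few stored vectors suffice [20]. Transpose-free methods such as BiCGSTAB and IDR try to keep this economy in floating point.

The paper has four main results. Write $p=\ln(1/u)$ for the precision, where $u$ is the unit roundoff.

First, rounding can make any method that economizes on inner products or on storage behave like an exact computation on a much larger matrix. This is a converse of Greenbaum's theorem [7], and it holds for all such methods at once.

Second, Question 1 has a nearly exact answer. For deterministic methods on positive definite equations, the least worst-case number of products plus inner products is, up to logarithmic factors,
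$$\min\{\sqrt\kappa\,\ln(1/\varepsilon),\; n^2/p\}.$$
This holds for precisions from logarithmic to nearly linear in $n$. In exact arithmetic the count is at most $3n+1$. Below the threshold $n^2/p$, Chebyshev iteration is asymptotically optimal. At the threshold, periodic reorthogonalization is nearly optimal.

Third, the answer to Question 2 is no. A deterministic transpose-free method with $n^{2-\eta}$ inner products, or with $n^{1-\eta}$ stored vectors, needs $\exp(\Omega(n^{\eta/3}))$ products on some normal matrix with condition number below 2.

Fourth, polynomials that are small on polylogarithmically many tiny intervals can require degree $\Omega(\sqrt\kappa)$. Musco, Musco and Sidford [11] proved the exponent $1/5$ and expected $1/2$.

The lower bounds extend to randomized methods, with $n^2/p^2$ in place of $n^2/p$. They concern worst-case rounding errors, as in standard error analysis. They do not concern algorithms that work on individual entries.

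Section 2 defines the methods and Section 3 states the squeezing theorem. Section 4 supplies the polynomial bounds. Sections 5 and 6 answer the two questions, and Section 7 reviews earlier work. All proofs are in the Appendix.

## 2. Matrix-Free Methods

The field $\mathbb F$ is $\mathbb R$ or $\mathbb C$. All norms are 2-norms.

> **Definition 1, Matrix-Free Methods.** A method of order $n$ holds vectors in $\mathbb F^n$ whose entries it cannot see. It starts with $b$. Each step does one of the following.
>
> 1. It forms a linear combination of held vectors.
> 2. It learns the inner product of two held vectors.
> 3. It obtains a *product* $Av+e$ from a held vector $v$, where $\|e\|\le u\|A\|\,\|v\|$.
>
> Any vector but the starting ones may be discarded. The steps and their coefficients are arbitrary functions of the inner products already learned. The method ends by naming a held vector $x$.
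>
> A *run* is an execution with some choice of the errors $e$. The method *fails* on $A$ and $b$ if some run has $\|b-Ax\|>\varepsilon\|b\|$.
>
> A *deterministic* method may be told $n$, $u$, $\varepsilon$ and a list containing the eigenvalues. A *randomized* method may also be told $A$, may toss coins, and may start with $s$ auxiliary vectors chosen independently of $b$. Its failure is judged separately for each outcome of the coins.

A method is thus a decision tree. Every branch is assumed finite, and bounds on resources are assumed to hold on every branch.

The definition is generous. Linear combinations and inner products are exact, and scalar computation is free. Only the products are rounded. Lower bounds therefore remain true when the other operations may also err. The definition covers Chebyshev iteration, conjugate gradients, Lanczos with any reorthogonalization, MINRES, GMRES with or without restarts, BiCGSTAB and IDR. It also covers their block, $s$-step and deflated variants.

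> **Definition 2, Frugal Methods.** Let $K$ be an integer with $1\le K\le n/8$, and let $\mu=\lfloor n/K\rfloor$.
>
> A deterministic method is *$K$-frugal* if it forms at most $n^2/(8K)$ inner products, **or** never holds more than $\mu-1$ vectors.
>
> A randomized method is *$K$-frugal* if $s\le\mu/4$ and, in addition, it forms at most $\mu^2/8$ inner products **or** never holds more than $\mu-1$ vectors.

One economy is enough. A frugal method may have unlimited storage, or it may form unlimited inner products.

## 3. Stretching and Squeezing

For a compact set $E\subset\mathbb C$, let
$$\tau_d(E)=\min\Big\{\max_{z\in E}|q(z)| \;:\; \deg q\le d,\ q(0)=1\Big\}.$$
This is the least residual that a polynomial of degree $d$ can guarantee for all spectra in $E$.

Let $A$ be diagonal with eigenvalues $\lambda_1,\dots,\lambda_K$. Stretch it to a matrix $A^S$ in which each $\lambda_k$ becomes many eigenvalues scattered over a tiny disc. Let $\Lambda$ be the matrix obtained from $A^S$ by moving those eigenvalues back to the centers.

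An exact run on $A^S$ can do no better than a polynomial on the discs. But the order of $A^S$ grows with the number of steps, so this says nothing yet about order $n$.

A *squeezing* is a linear map $\Psi$ into $\mathbb F^n$ that sends the $k$th cluster into the $k$th eigenspace of $A$. It satisfies
$$\Psi A^Sv=A\,\Psi v+\Psi(A^S-\Lambda)v ,$$
and the last term can pass for a rounding error. The method notices nothing if $\Psi$ preserves the inner products it asks for.

Each such request is one linear equation for the positive semidefinite blocks $\Psi_k^*\Psi_k$. A solvable system of $V$ such equations has a solution whose squared ranks sum to at most $2V$. The whole run therefore fits in about $\sqrt{2KV}$ dimensions, however many products it contains.

> **Theorem 1.** Let $1\le K\le n/8$, let $0<u\le\varepsilon<1$, and let $T\ge1$. Let $\lambda_1,\dots,\lambda_K\in\mathbb F$, not necessarily distinct, satisfy $|\lambda_k|\ge1$. Let $E$ be the union of the closed complex discs with these centers and radius
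> $$\rho=\frac{u}{2n^2T^3}.$$
> If $\tau_{T+1}(E)>4\varepsilon$, then the following hold.
>
> (a) Every $K$-frugal deterministic method with at most $T$ products fails for some $b$ and some diagonal $A$ whose diagonal entries are among the $\lambda_k$. The errors in the failing run can be taken to satisfy $|e_j|\le u|a_{jj}v_j|$ in every entry.
>
> (b) Let $A$ consist of $K$ diagonal blocks $\lambda_kI$, each of order at least $\mu$. There is a distribution of unit vectors $b$ on which every $K$-frugal randomized method with at most $T$ products fails with probability at least $1-Ke^{-\mu/4}$.
>
> (Proved in the Appendix.)

The errors in (a) are those that the standard model allows for $n$ scalar multiplications. Definition 1 is unitarily invariant, so with normwise errors the diagonal matrix can be replaced by any unitarily similar one.

## 4. Screens

Theorem 1 is strongest when few discs make $\tau_d$ large. A few tiny discs, well placed, hinder polynomials almost as much as a solid set does.

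### 4a. An Interval

For the whole interval $[1,\kappa]$, the quantity $\tau_d$ decays like $\exp(-2d/\sqrt\kappa)$. Discs achieve nearly the same rate.

> **Theorem 2.** Let $\kappa\ge64$, $0<\delta\le1$ and $0<\rho\le1/2$. There are at most $\delta^{-1}\ln^2\!\kappa\,\ln(\kappa^2/\rho)$ discs of radius $\rho$, centered in $[1,\kappa]$, whose union $E$ satisfies
> $$\tau_d(E)\ge\exp\Big(-\frac{2(1+\delta)\,d}{\sqrt{\kappa-1}}\Big)\qquad\text{for all } d .$$
> (Proved in the Appendix.)

> **Corollary to Theorem 2.** There are at most $\ln^2\!\kappa\,\ln(\kappa^3/\rho)$ real intervals of half-width $\rho$, centered in $[1,\kappa]$, whose union has $\tau_d\ge\exp(-5d/\sqrt{\kappa-1})$ for all $d$. (Proved in the Appendix.)

The Corollary gives the exponent $1/2$ expected in [11]. It uses one more factor of $\ln\kappa$ in the number of intervals than the construction there.

### 4b. An Annulus

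No polynomial with $q(0)=1$ is small on an annulus that surrounds the origin. Rings of discs come exponentially close to this behavior.

> **Theorem 3.** Let $J\ge1$ be an integer and $0<\rho\le1/2$. There are at most $13J^2\ln(4/\rho)$ discs of radius $\rho$, with centers in $1\le|z|<2$, whose union $E$ satisfies
> $$\tau_d(E)\ge\exp(-d/2^{J+2})\qquad\text{for all } d .$$
> (Proved in the Appendix.)

## 5. Positive Definite Equations

> **Theorem 4.** Let $\kappa\ge64$, $0<\delta\le1$ and $0<u\le\varepsilon<1/4$. Put
> $$K=\big\lceil 4\delta^{-1}\ln^2\!\kappa\,\ln(n\kappa/u)\big\rceil$$
> and suppose $n\ge8K$. If
> $$1\le T<\frac{\sqrt{\kappa-1}}{2(1+\delta)}\,\ln\frac1{4\varepsilon}-1,$$
> then conclusions (a) and (b) of Theorem 1 hold for some $\lambda_1,\dots,\lambda_K$ in $[1,\kappa]$. (Proved in the Appendix.)

Thus a deterministic method that beats this number of products must form more than $n^2/(8K)$ inner products, and must also store at least $\lfloor n/K\rfloor$ vectors. Nothing requires $T$ to be smaller than $n$. In exact arithmetic, conjugate gradients would solve the same equations in $K$ steps.

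Two classical methods show that the bound is nearly sharp.

> **Theorem 5.** Let $\kappa\ge4$, $0<\varepsilon\le1$, $\Gamma=72\,n^{3/2}\kappa/\varepsilon$ and $u\le\Gamma^{-3}$. Let $A$ be Hermitian with eigenvalues in $[1,\kappa]$. Neither of the following methods fails.
>
> (a) Chebyshev iteration, with at most $\lceil\frac12\sqrt\kappa\,\ln(4/\varepsilon)\rceil$ products and no inner products.
>
> (b) Lanczos with periodic reorthogonalization, with at most $n$ products and at most $6n+4n^2(\ln\Gamma)/p$ inner products.
>
> Moreover, with reorthogonalization at every step, $n$ products and $O(n^2)$ inner products suffice for any $A$ with singular values in $[1,\kappa]$. (Proved in the Appendix.)

The ratio of the product counts in Theorems 5(a) and 4 tends to $1+\delta$ as $\kappa\to\infty$ and $\varepsilon\to0$.

> **Corollary to Theorem 5.** Let $\kappa\ge64$, $\varepsilon\le1/16$ and
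> $$3\ln\Gamma\le p\le \frac{n}{48\ln^2\!\kappa}.$$
> Consider deterministic methods that fail on no Hermitian system with eigenvalues in $[1,\kappa]$. Let $N$ be the least worst-case number of products plus inner products among them. Then
> $$\min\Big\{\frac{\sqrt\kappa\,\ln(1/\varepsilon)}{20},\ \frac{n^2}{48\,p\ln^2\!\kappa}\Big\}\le N\le\min\Big\{\sqrt\kappa\,\ln\frac4\varepsilon,\ 7n+\frac{4n^2\ln\Gamma}{p}\Big\}.$$
> (Proved in the Appendix.)

Suppose the vector operations are done one at a time in working precision, so that each costs at least order $np$ bit operations. For $\kappa\ge n^4$ the total is then $\Omega(n^3/\ln^2\!\kappa)$ at every precision in this range. Longer words save inner products only in proportion to what they cost.

## 6. Unsymmetric Equations

Definition 1 allows no products with $A^*$. With such products, well-conditioned equations are easy. Without them, frugal methods can be exponentially slow.

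> **Theorem 6.** Let $\mathbb F=\mathbb C$, let $0<u\le\varepsilon\le1/6$, and let $J\ge1$ be an integer. Put
> $$K=\big\lceil65J^2\big(J+\ln(n/u)\big)\big\rceil$$
> and suppose $n\ge8K$. Then conclusions (a) and (b) of Theorem 1 hold with $T=2^J-1$, for some $\lambda_k$ with $1\le|\lambda_k|<2$. (Proved in the Appendix.)

Fix $0<\eta\le1$, suppose $p\le n^{\eta/3}$, and take $J=\lfloor n^{\eta/3}/25\rfloor$. For large $n$ this gives $K\le n^\eta/8$, which yields the third result of the Introduction.

Part (b) covers methods with random shadow vectors. With a fixed number of stored vectors and $p=O(\ln n)$, they need $\exp(\Omega((n/\ln n)^{1/3}))$ products. By Theorem 5, full orthogonalization needs only $n$.

The same conclusions hold, with normwise errors, for real normal matrices of order $2n$. To see this, identify $\mathbb R^{2n}$ with $\mathbb C^n$. A real method is then a complex method that uses only real coefficients and the real parts of inner products.

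## 7. Antecedents

The pattern of stretching a matrix, computing with it, and squeezing the result is Grcar's [6]. He used it to construct algorithms. Here it constructs rounding errors, and the squeezing is fitted to the method.

Building on Paige's analysis [13], Greenbaum [7] showed that rounded Lanczos and conjugate gradient recurrences are exact for a larger matrix whose eigenvalues lie in tiny intervals. That gives an upper bound for those methods. Musco, Musco and Sidford [11] showed that this upper bound can be as poor as $\Omega(\kappa^{1/5})$. They noted that this is not a lower bound on the methods themselves, and asked whether it can be made one. Theorem 1 does so for worst-case errors and multiple eigenvalues, and for every frugal method. Sinha [18] gives recent rounding examples for particular symmetric Krylov methods.

Lower bounds on matrix-vector products go back to Nemirovsky [12]. Dereziński, Epperly and Meyer [3] prove them for general randomized algorithms. Such bounds cannot exceed $n$, because $n$ exact products reveal the matrix.

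Vasin and Gasnikov [19] use complex eigenvalues and potential theory against gradient methods with relative errors. Their device resembles the stretching step here, and the order of their matrix likewise grows with the number of steps. Memory lower bounds for general convex optimization begin with Marsden, Sharan, Sidford and Valiant [10]. Faber and Manteuffel [4] characterize the matrices for which short recurrences give optimal iterates in exact arithmetic. Theorem 6 asks only that the residual be reduced by a constant factor.

Three lemmas in the Appendix are borrowed. The extremal measure is the characterization of Rivlin and Shapiro [16]. The rank reduction is due to Barvinok [2] and Pataki [14]. The choice of signs is Bang's [1].

Both methods of Theorem 5 are old. Periodic reorthogonalization comes from Grcar's thesis [5], and Simon [17] refined it. A short analysis is included only to match the lower bound within the same model.

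Peng and Vempala [15] solve sparse systems of polynomial condition number in fewer bit operations than matrix multiplication. Kelner [9] solves systems with $m$ nonzeroes in $\widetilde O(mn\log(\kappa/\varepsilon))$ bit operations. These algorithms are given the entries of $A$ and are not confined to Definition 1. Theorem 4 shows that no rearrangement of fixed-precision vector operations, done one at a time, can be guaranteed under standard error bounds to match Kelner's.

The present bounds do not cover independent random errors, or methods that vary the precision from product to product. For randomized methods, the gap between $n^2/p^2$ and $n^2/p$ remains open.

## References

[1] T. Bang, *A solution of the "plank problem"*, Proc. Amer. Math. Soc. **2**:990–993 (1951).

[2] A. I. Barvinok, *Problems of distance geometry and convex properties of quadratic maps*, Discrete Comput. Geom. **13**:189–202 (1995).

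[3] M. Dereziński, E. N. Epperly and R. A. Meyer, *The matrix-vector complexity of $Ax=b$*, arXiv:2602.04842 (2026).

[4] V. Faber and T. Manteuffel, *Necessary and sufficient conditions for the existence of a conjugate gradient method*, SIAM J. Numer. Anal. **21**:352–362 (1984).

[5] J. F. Grcar, *Analyses of the Lanczos Algorithm and of the Approximation Problem in Richardson's Method*, Ph.D. thesis, University of Illinois at Urbana-Champaign, 1981.

[6] J. F. Grcar, *Matrix stretching for linear equations*, Sandia report SAND90-8723 (1990), arXiv:1203.2377.

[7] A. Greenbaum, *Behavior of slightly perturbed Lanczos and conjugate-gradient recurrences*, Linear Algebra Appl. **113**:7–63 (1989).

[8] M. R. Hestenes and E. Stiefel, *Methods of conjugate gradients for solving linear systems*, J. Res. Nat. Bur. Standards **49**:409–436 (1952).

[9] J. A. Kelner, *Solving linear systems in $\widetilde O(mn\log\frac\kappa\epsilon)$ bit operations*, arXiv:2609.38101 (2026).

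[10] A. Marsden, V. Sharan, A. Sidford and G. Valiant, *Efficient convex optimization requires superlinear memory*, COLT 2022.

[11] C. Musco, C. Musco and A. Sidford, *Stability of the Lanczos method for matrix function approximation*, SODA 2018, arXiv:1708.07788.

[12] A. S. Nemirovsky, *Information-based complexity of linear operator equations*, J. Complexity **8**:153–175 (1992).

[13] C. C. Paige, *Accuracy and effectiveness of the Lanczos algorithm for the symmetric eigenproblem*, Linear Algebra Appl. **34**:235–258 (1980).

[14] G. Pataki, *On the rank of extreme matrices in semidefinite programs and the multiplicity of optimal eigenvalues*, Math. Oper. Res. **23**:339–358 (1998).

[15] R. Peng and S. Vempala, *Solving sparse linear systems faster than matrix multiplication*, SODA 2021.

[16] T. J. Rivlin and H. S. Shapiro, *A unified approach to certain problems of approximation and minimization*, J. Soc. Indust. Appl. Math. **9**:670–699 (1961).

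[17] H. D. Simon, *The Lanczos algorithm with partial reorthogonalization*, Math. Comp. **42**:115–142 (1984).

[18] M. Sinha, *Finite-precision symmetric Krylov methods: exact rounding examples, block Paige identities, and a variable-block Lanczos model*, arXiv:2609.08066 (2026).

[19] A. Vasin and A. Gasnikov, *Applying potential theory to lower bounds for gradient methods with a relative error oracle*, arXiv:2611.38643 (2026).

[20] D. H. Wiedemann, *Solving sparse linear equations over finite fields*, IEEE Trans. Inform. Theory **32**:54–62 (1986).

## Appendix. Proofs

> **Lemma 1 to Theorem 1.** Let $E$ be a finite union of closed discs. There is a finitely supported probability measure $\omega$ on $E$ such that $\int|q|^2d\omega\ge\tau_d(E)^2$ whenever $\deg q\le d$ and $q(0)=1$.

*Proof.* Let $q_*$ attain $\tau_d(E)$, and let $Z\subset E$ be the set where $|q_*|=\tau_d(E)$. Consider the points
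$$\overline{q_*(z)}\,(z,z^2,\dots,z^d)\in\mathbb C^d,\qquad z\in Z .$$
Suppose their convex hull misses the origin. A separating hyperplane then gives a polynomial $r$ of degree at most $d$, with $r(0)=0$ and $\operatorname{Re}(\overline{q_*}\,r)<0$ on $Z$. For small $t>0$, the polynomial $q_*+tr$ is better than $q_*$, which is impossible.

So the origin is a finite convex combination of these points. Its weights define $\omega$, and $\int\overline{q_*}\,r\,d\omega=0$ for every $r$ of degree at most $d$ with $r(0)=0$. Hence $\int|q_*+r|^2d\omega\ge\int|q_*|^2d\omega=\tau_d(E)^2$. *End of proof.*

> **Lemma 2 to Theorem 1.** Suppose a system of $\mathbb F$-valued linear equations in Hermitian matrices $P_1,\dots,P_K$ over $\mathbb F$ has a positive semidefinite solution. Then it has one for which, for every set $I$ of indices,
> $$\sum_{k\in I}(\operatorname{rank}P_k)^2\le 2m_I,$$
> where $m_I$ counts the equations that involve some $P_k$ with $k\in I$.

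*Proof.* Take a positive semidefinite solution of least total rank, with ranks $r_k$. Consider Hermitian perturbations $(\Delta_k)_{k\in I}$ supported on the ranges of the $P_k$.

Over $\mathbb C$, they form a real space of dimension $\sum_Ir_k^2$, and the equations impose at most $2m_I$ real conditions. Over $\mathbb R$, the dimension is at least $\frac12\sum_Ir_k^2$, and there are $m_I$ conditions.

If the inequality fails, some nonzero $\Delta$ therefore preserves every equation. After a change of sign, $\Delta$ has a negative eigenvalue. Increase $t$ from zero until some $P_k+t\Delta_k$ becomes singular on the range of $P_k$. This gives a solution of smaller total rank. *End of proof.*

> **Lemma 3 to Theorem 1.**
>
> (i) For vectors $v_1,\dots,v_T$ in an inner product space, some $w$ with $\|w\|\le1$ has $|\langle v_t,w\rangle|\ge\|v_t\|/T$ for all $t$.
>
> (ii) Let the coordinates of $\mathbb F^n$ be divided into blocks, and let $y_1,\dots,y_T\in\mathbb F^n$. For some block diagonal unitary $U$ over $\mathbb F$, every entry of every $Uy_t$ has modulus at least $\theta=1/(2Tn^{3/2})$ times the norm of its block.

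*Proof.* (i) Omit zero vectors and normalize the others. Choose signs $\sigma_t$ to maximize the norm of $y=\sum\sigma_tv_t$. The inequality $\|y-2\sigma_tv_t\|\le\|y\|$ gives $\operatorname{Re}\sigma_t\langle v_t,y\rangle\ge1$. Take $w=y/T$.

(ii) Choose the blocks of $U$ from Haar measure. A coordinate of a uniform unit vector in $\mathbb R^m$ has modulus below $\theta$ with probability at most $\theta\sqrt m$. Here $m\le2n$, and there are at most $Tn$ entries. The probability that any is too small is at most $Tn\theta\sqrt{2n}<1$. *End of proof.*

**Proof of Theorem 1.** The proof has five steps.

*Step 1, stretching.* Take $\omega$ from Lemma 1 with $d=T+1$. Write $\omega=\sum\beta_k\omega_k$, where $\omega_k$ is a finitely supported probability measure on the $k$th disc, $\beta_k\ge0$ and $\sum\beta_k=1$.

In case (a), put $m_k=1$ and $\xi_k=1$. In case (b), let $m_k$ be the order of the $k$th block of $A$, and let the $\xi_k$ be independent uniform unit vectors in $\mathbb F^{m_k}$. In that case $b$ is the vector with blocks $\sqrt{\beta_k}\,\xi_k$. Fix the coins and the auxiliary vectors $g_1,\dots,g_s$. In case (a), $s=0$.

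Let $H_k=L^2(\omega_k;\mathbb C^{m_k})$ and $H=\bigoplus H_k$. When $\mathbb F=\mathbb R$, regard these as real spaces, using the real part of the inner product. A subscript $k$ denotes the component in $H_k$. The constant functions embed $\mathbb F^{m_k}$ isometrically in $H_k$. This places the $g_j$ in $H$, along with the unit vector $b^S$ whose components are $\sqrt{\beta_k}\,\xi_k$.

Let $A^S$ be multiplication by $z$, and let $\Lambda$ be multiplication by $\lambda_k$ on $H_k$. Then $\|A^S-\Lambda\|\le\rho$ on each $H_k$.

Run the method on $A^S$ and $b^S$ without errors. Let $v_1,v_2,\dots$ be the at most $T$ vectors it multiplies, and let $x^S$ be its output. Put
$$f_t=(A^S-\Lambda)v_t,\qquad r=b^S-\Lambda x^S .$$

*Step 2, the stretched run is inaccurate.* Let $d_k$ be the distance from $\xi_k$ to the span of $g_{1,k},\dots,g_{s,k}$. In case (a), $d_k=1$.

In case (b), $d_k^2$ is distributed as $Y/(X+Y)$. Here $X$ and $Y$ are independent chi-squared variables with $i$ and $m-i$ degrees of freedom, where $m\ge\mu$ and $i\le m/4$. So
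$$\Pr(d_k<\tfrac12)\le\mathbb E\,e^{(X-3Y)/4}=2^{i/2}(5/2)^{-(m-i)/2}\le e^{-m/4}\le e^{-\mu/4}.$$
Outside an event of probability at most $Ke^{-\mu/4}$, all $d_k\ge1/2$. Assume this from now on.

The stretched residual has the form
$$b^S-A^Sx^S=q(z)\,b^S+\sum_jq_j(z)\,g_j,\qquad q(0)=1,\quad\deg q\le T+1 .$$
In each component, project the values orthogonally to the auxiliary vectors. This gives
$$\|b^S-A^Sx^S\|^2\ge\sum_k\beta_kd_k^2\int|q|^2d\omega_k\ge\tfrac14\tau_{T+1}(E)^2>4\varepsilon^2 .$$
If $\|r\|\le\varepsilon$, then $\|x^S\|\le\|\Lambda x^S\|\le2$, and so $\|b^S-A^Sx^S\|\le\varepsilon+2\rho\le2\varepsilon$. This contradiction shows that $\|r\|>\varepsilon$.

*Step 3, squeezing when inner products are few.* Suppose the run asks for $V$ inner products. By Lemma 3(i), choose $w_k\in H_k$ with $\|w_k\|\le1$ and $|\langle v_{t,k},w_k\rangle|\ge\|v_{t,k}\|/T$ for all $t$. Seek operators
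$$G_k=w_kw_k^*+P_k,\qquad P_k\succeq0,$$
that give the following quantities the same values as $G_k=I$ does.

1. The sum $\sum_k\langle G_ky_k,y'_k\rangle$, for each requested pair $(y,y')$ and for the pair $(r,r)$.
2. For each $k$, the numbers $\langle G_ky,y'\rangle$ with $y,y'$ among $\xi_k,g_{1,k},\dots,g_{s,k}$.
3. For each $k$, the sum $\sum_t\langle G_kf_{t,k},f_{t,k}\rangle/\|v_{t,k}\|^2$, taken over those $t$ with $v_{t,k}\ne0$.

These are linear equations for the $P_k$, and $P_k=I-w_kw_k^*$ solves them. Lemma 2 gives a solution whose ranks $r_k$ satisfy, for every $I$,
$$\sum_{k\in I}r_k^2\le2V+2+|I|\big((s+1)(s+2)+2\big).$$

In case (a), take all the indices. Since $V\le n^2/(8K)$ and $K\le n/8$, the Cauchy–Schwarz inequality gives
$$\sum_k\operatorname{rank}G_k\le K+\sqrt{K(2V+6K)}\le\frac n8+\sqrt{\frac{n^2}4+\frac{6n^2}{64}}\le n .$$
Choose orders $n_k\ge\operatorname{rank}G_k$ that sum to $n$, and let $A$ have diagonal blocks $\lambda_kI$ of these orders.

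In case (b), put $n_k=m_k$ and take $I=\{k\}$. Since $\mu\ge8$,
$$r_k^2\le\mu^2/4+(\mu/4+1)(\mu/4+2)+4\le(\mu-1)^2 .$$
So again $\operatorname{rank}G_k\le n_k$.

Let $\Psi_k$ be $G_k^{1/2}$ followed by an isometry of its range into $\mathbb F^{n_k}$, and let $\Psi=\bigoplus\Psi_k$. In case (a), define $b=\Psi b^S$, which is a unit vector by the second group of equations. In case (b), the same equations allow the isometry to be chosen so that $\Psi_k$ fixes $\xi_k$ and every $g_{j,k}$.

The sum in the third group is at most $T\rho^2$. Also $\|\Psi_kv_{t,k}\|\ge|\langle v_{t,k},w_k\rangle|$. Therefore
$$\|\Psi_kf_{t,k}\|\le\sqrt T\,\rho\,\|v_{t,k}\|\le T^{3/2}\rho\,\|\Psi_kv_{t,k}\| .\tag{1}$$
This also holds when $v_{t,k}=0$, because then $f_{t,k}=0$.

Since $\Psi\Lambda=A\Psi$, it follows that $\Psi A^Sv_t=A\Psi v_t+\Psi f_t$. Now run the method on $A$ and $b$ with errors $e_t=\Psi f_t$. By induction on the steps, every vector is the image of its stretched counterpart, every inner product has its stretched value, and so every decision is the same. The output is $x=\Psi x^S$, and
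$$\|b-Ax\|=\|\Psi r\|=\|r\|>\varepsilon .$$

*Step 4, squeezing when stored vectors are few.* Suppose instead that at most $\mu-1$ vectors are held. In case (a), choose any block orders $n_k\ge\mu$ that sum to $n$. In case (b), put $n_k=m_k$.

The squeezing now changes as the run proceeds. Maintain isometries $\Psi_k$ into $\mathbb F^{n_k}$, defined on the span of the $k$th components of the held vectors. In case (b), they start as the identity. In case (a), they start arbitrarily and $b=\Psi b^S$.

Before the $t$th product, extend $\Psi_k$ isometrically to include $f_{t,k}$. This is possible because the enlarged span has dimension at most $\mu$. Use the error $e_t=\Psi f_t$, which satisfies (1). Afterwards, restrict $\Psi_k$ to the span of the components still held.

Every held vector remains the image of its stretched counterpart, so all inner products agree. Both $b^S$ and $x^S$ are held at the end. Hence again $\|b-Ax\|=\|r\|>\varepsilon$.

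*Step 5, the errors are admissible.* Let $y_t$ be the vector multiplied in the $t$th product of the squeezed run. By (1),
$$\|e_t\|\le T^{3/2}\rho\,\|y_t\|\le u\|A\|\,\|y_t\| .$$
This proves (b).

For (a), apply the matrix $U$ of Lemma 3(ii) to $b$ and to every vector and error of the run. Since $U$ commutes with $A$, the result is again a failing run. Inequality (1) holds block by block. So each entry of the new error has modulus at most $T^{3/2}\rho/\theta\le u$ times that of the corresponding entry of $Uy_t$. Finally, $|a_{jj}|\ge1$. *End of proof.*

> **Lemma to Theorems 2 and 3.** Let $E$ be the union of discs with radius $\rho<1$ and centers $\lambda_j$, where $|\lambda_j|\ge1$. Let weights $w_j>0$ sum to 1, and put
> $$\Phi(z)=\sum_jw_j\ln|1-z/\lambda_j| .$$
> If $\Phi(z)\ge-g$ whenever $|z-\lambda_j|\ge\rho$ for all $j$, then $\tau_d(E)\ge e^{-dg}$.

*Proof.* Let $\deg q\le d$ and $q(0)=1$. The function $\ln|q|-d\,\Phi$ is subharmonic outside $E$ and bounded above near infinity. It vanishes at the origin. On the boundary of $E$ it is at most $\ln\max_E|q|+dg$. By the maximum principle, this last number is nonnegative. *End of proof.*

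**Proof of Theorem 2.** The plan is to tilt the equilibrium measure of $[1,\kappa]$ slightly. The tilt creates a surplus of potential, which pays for replacing the measure by point masses.

Put
$$\alpha=\frac{\delta}{4\ln\kappa},\qquad a=\frac12-\alpha,\qquad c=\pi\cot\pi a=\pi\tan\pi\alpha .$$
Then $\alpha<1/16$ and $\pi^2\alpha\le c\le4\pi\alpha$. Let $\nu$ be the probability measure on $[1,\kappa]$ with density
$$\frac{\sin\pi a}{\pi}\,(t-1)^{a-1}(\kappa-t)^{-a}.$$

The Cauchy transform $\int d\nu(t)/(z-t)$ is the branch of $(z-1)^{a-1}(z-\kappa)^{-a}$ that behaves like $1/z$ at infinity, because the two have the same jump across the interval. On the interval, its real part is $c$ times the density. It is negative to the left of the interval and positive to the right.

This real part is the derivative of $W(x)=\int\ln|1-x/t|\,d\nu(t)$, and $W(0)=0$. Hence
$$W(x)=-\gamma+c\,\nu([1,x])\ \text{ on }[1,\kappa],\qquad W(x)\ge-\gamma\ \text{ on }\mathbb R,\tag{2}$$
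where
$$\gamma=\int_0^1(1-x)^{a-1}(\kappa-x)^{-a}\,dx\le\gamma_0:=\frac{(\kappa-1)^{-a}}{a}.$$

Put $L=\ln(\kappa^2/\rho)$ and $\sigma=\alpha\gamma_0$. Define
$$m_j=\min\Big\{1,\ \frac\sigma c\big((1+c/L)^j-1\big)\Big\},$$
stopping at the first index with $m_j=1$. Cut $[1,\kappa]$ into consecutive intervals $I_1,I_2,\dots$ with masses $w_j=m_j-m_{j-1}$. By construction,
$$w_jL\le c\,m_{j-1}+\sigma.\tag{3}$$
Since $c/\sigma\le2\pi\sqrt\kappa\le\kappa-1$ and $c\le L$, the number of intervals is at most
$$1+\frac{\ln(1+c/\sigma)}{\ln(1+c/L)}\le1+\frac{2L\ln\kappa}{\pi^2\alpha}\le\frac{L\ln\kappa}{4\alpha}=\frac{L\ln^2\!\kappa}{\delta}.$$

Choose $\lambda_j\in I_j$ so that $1/\lambda_j$ is the $\nu$-average of $1/t$ over $I_j$. Let $z$ be at distance at least $\rho$ from every $\lambda_j$, and put $x=\operatorname{Re}z$.

If $x$ is not interior to $I_i$, then $\ln|1-xy|$ is a concave function of $y=1/t$ for $t\in I_i$. Jensen's inequality gives
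$$w_i\ln|1-z/\lambda_i|\ge w_i\ln|1-x/\lambda_i|\ge\int_{I_i}\ln|1-x/t|\,d\nu(t).$$
If $x$ is interior to no interval, it follows that $\Phi(z)\ge W(x)\ge-\gamma$.

Suppose $x$ is interior to $I_j$. Then $|1-z/\lambda_j|\ge\rho/\kappa$, while $|1-x/t|\le\kappa$ on $I_j$. So the $j$th term falls short of its integral by at most $w_jL$. By (2) and (3),
$$\Phi(z)\ge W(x)-w_jL\ge-\gamma+c\,m_{j-1}-w_jL\ge-\gamma-\sigma .$$

The Lemma therefore applies with
$$g=(1+\alpha)\gamma_0=\frac{2}{\sqrt{\kappa-1}}\cdot\frac{1+\alpha}{1-2\alpha}\,(\kappa-1)^\alpha\le\frac{2\,e^{\delta/5}e^{\delta/4}}{\sqrt{\kappa-1}}\le\frac{2(1+\delta)}{\sqrt{\kappa-1}} .$$
*End of proof.*

**Proof of the Corollary to Theorem 2.** Apply the Theorem with $\delta=1$ and radius $\rho/\sqrt\kappa$. Suppose $\deg q\le d$ and $|q|\le M$ on $[\lambda-\rho,\lambda+\rho]$. Bernstein's inequality gives $|q(z)|\le M|\zeta|^d$, where $|\zeta|\ge1$ and $\zeta+1/\zeta=2(z-\lambda)/\rho$.

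If $|z-\lambda|\le\rho/\sqrt\kappa$, then $|\zeta|-1/|\zeta|\le2/\sqrt\kappa$, so $|\zeta|\le e^{1/\sqrt\kappa}$. Passing from discs to intervals thus costs at most a factor $e^{d/\sqrt\kappa}$. *End of proof.*

**Proof of Theorem 3.** Put $L=\ln(4/\rho)\ge2$, $R=e^{8L}$ and $k=\lceil12JL\rceil$. The centers are the solutions of $z^k=R^{i-1}$ for $i=1,\dots,J$. There are $kJ\le13J^2L$ of them, and their moduli lie in $[1,e^{2/3}]\subset[1,2)$.

Give each center on ring $i$ the weight $2^i/(kS)$, where $S=\sum_{i=1}^J2^i\ge2^J$. Then
$$kS\,\Phi(z)=\sum_{i=1}^J2^i\ln\big|1-z^k/R^{i-1}\big| .$$

Let $z$ be at distance at least $\rho$ from every center. Each logarithm is then at least $-L$. Indeed, if $|y^k-1|<\rho/4$, then $y$ is a $k$th root of unity times $(1+\xi)^{1/k}$ with $|\xi|<\rho/4$. So $y$ lies within $\rho/2$ of that root, and the ring radii are below 2.

Choose $j$ so that $|z|^k\ge R^{j-3/2}$ unless $j=1$, and $|z|^k\le R^{j-1/2}$ unless $j=J$. The terms of the sum are bounded as follows.

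- The terms with $i>j$ total at least $-\sum_{i>j}2^{i+1}R^{j-i+1/2}\ge-2^j$.
- The term with $i=j$ is at least $-2^jL$.
- The terms with $i<j$ are nonnegative. The term with $i=j-1$ is at least $2^{j-1}(4L-1)\ge2^j(L+1)$.

The sum is therefore nonnegative when $j>1$, and at least $-2(L+1)\ge-3L$ when $j=1$. Thus $\Phi(z)\ge-3L/(kS)\ge-2^{-J-2}$, and the Lemma applies. *End of proof.*

**Proof of Theorem 4.** Here $T\le\sqrt\kappa/(2u)$, so the radius in Theorem 1 satisfies $\kappa^2/\rho\le(n\kappa/u)^4$. Theorem 2 therefore uses at most $K$ discs. Repeat centers to obtain exactly $K$. The hypothesis on $T$ gives $\tau_{T+1}(E)>4\varepsilon$, so Theorem 1 applies. *End of proof.*

**Proof of Theorem 5.** Assume $\|b\|=1$.

*Part (a).* Let $C_j$ be the Chebyshev polynomials of the first kind. Put
$$B=\frac{(\kappa+1)I-2A}{\kappa-1},\qquad t=\frac{\kappa+1}{\kappa-1},\qquad d=\Big\lceil\tfrac12\sqrt\kappa\,\ln\frac4\varepsilon\Big\rceil .$$
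Then $d\le2\sqrt\kappa/\varepsilon$ and $C_d(t)\ge2/\varepsilon$. The recurrence
$$y_0=0,\qquad y_1=\frac{2b}{\kappa-1},\qquad y_{j+1}=2By_j-y_{j-1}+\frac{4C_j(t)}{\kappa-1}\,b$$
gives $Ay_j=C_j(t)b-C_j(B)b$. Hence $\|y_j\|\le2C_d(t)$ for $j\le d$. The output is $y_d/C_d(t)$.

Let $\tilde y_j$ be the computed vectors. Step $j$ commits an error of at most $8u\|\tilde y_j\|$. This error is propagated by a Chebyshev polynomial of the second kind in $B$, whose norm is at most $d$. So
$$\|\tilde y_j-y_j\|\le8d^2u\max_{i<j}\|\tilde y_i\| .$$
Since $24d^2u\le1$, induction gives $\|\tilde y_j\|\le3C_d(t)$. The final residual is at most $1/C_d(t)+24\kappa d^2u\le\varepsilon$.

*Part (b).* Scale $A$ so that $\|A\|\le1$ and $\|A^{-1}\|\le\kappa$. Put
$$\theta=\frac{\varepsilon}{8\kappa},\qquad\Omega=(u/\Gamma)^{1/2}.$$
Then $\Gamma=9n^{3/2}/\theta$ and $n\Omega\le1/2$. Let $g\ge1$ be the largest integer with $\Gamma^{2g+1}\le1/u$. Then $\Gamma^gu\le\Omega$ and $g+2\ge p/(2\ln\Gamma)$.

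Start with $q_0=0$ and $q_1=b$, and write $Q_j=[q_1,\dots,q_j]$. Step $j$ obtains $w_j=Aq_j+e_j$ and forms
$$y=w_j-\langle w_j,q_j\rangle q_j-\langle w_j,q_{j-1}\rangle q_{j-1}.$$
A *long* step then replaces $y$ by $y-Q_jQ_j^*y$, while a *short* step does not. The process stops if $\|y\|\le\theta$. Otherwise it sets $q_{j+1}=y/\|y\|$. Two long steps alternate with $g$ short ones.

Let $\omega_j$ be the largest of $u$ and the numbers $|\langle q_j,q_i\rangle|$ with $i<j$. Suppose $\omega_i\le\Omega$ for all $i\le j$. Then $j\le n$, and the singular values of $Q_j$ lie in $[0.7,1.3]$.

For $i<j$, the vector $w_i$ is a combination of $q_1,\dots,q_{i+1}$ whose coefficients have moduli summing to at most $3\sqrt n$. For $i\le j-2$, symmetry therefore gives
$$|\langle w_j,q_i\rangle|\le|\langle q_j,w_i\rangle|+2u\le3\sqrt n\,\omega_j+2u .$$
Put $m=\max(\omega_j,\omega_{j-1})$. Before any reorthogonalization, it follows that $|\langle y,q_i\rangle|\le9\sqrt n\,m$ for $i\le j-2$. For $i=j-1$ and $i=j$, the bound $2\omega_j$ is immediate.

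A short step thus gives $\omega_{j+1}\le\Gamma m$. A long step replaces $Q_j^*y$ by $(I-Q_j^*Q_j)Q_j^*y$. The new inner products are then at most $\Gamma\Omega m\le\Gamma\Omega^2=u$. So two long steps reset $m$ to $u$, and $g$ short steps raise it to at most $\Gamma^gu\le\Omega$. The supposition persists, and the process stops at some step $j\le n$.

At that step, $AQ_j=Q_jH+F$ for a known square matrix $H$, with
$$\|F\|\le\sqrt n\,u+\theta\le\frac{\varepsilon}{4\kappa}.$$
For every vector $z$, this gives $1.3\|Hz\|\ge(0.7-0.25)\|z\|/\kappa$. Hence $\|H^{-1}\|\le3\kappa$. Let $h$ be the first column of $H^{-1}$, and output $x=Q_jh$. The residual is $-Fh$, whose norm is at most $3\varepsilon/4$.

Each step uses three inner products, and each long step uses at most $n$ more. There are at most $2n/(g+2)+2$ long steps. With one more inner product to normalize $b$, the stated count follows.

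Finally, if every step is long, then $Q_j$ is exactly orthonormal for any $A$. The residual estimate above did not use symmetry, so it proves the last assertion. *End of proof.*

**Proof of the Corollary to Theorem 5.** The upper bound is Theorem 5. For the lower bound, use Theorem 4 with $\delta=1$. Since $\ln(n\kappa/u)\le4p/3$, the number $K$ is at most $6p\ln^2\!\kappa\le n/8$. The limit on $T$ in that theorem exceeds both 1 and $\sqrt\kappa\,\ln(1/\varepsilon)/20$. A method whose total count is below the stated minimum is therefore $K$-frugal and uses too few products, so it fails. *End of proof.*

**Proof of Theorem 6.** With $T=2^J-1$, the radius in Theorem 1 satisfies $\ln(4/\rho)\le5\big(J+\ln(n/u)\big)$. Theorem 3 therefore uses at most $K$ discs, and gives
$$\tau_{T+1}(E)\ge e^{-1/4}>4\varepsilon .$$
Repeat centers to obtain exactly $K$, and apply Theorem 1. *End of proof.*
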